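\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\V}{\mathbf V}
\newcommand{\G}{\mathbf G}
\newcommand{\Qlb}{\overline{\mathbf Q}_\ell}
\newcommand{\Xbar}{\overline X}
\newcommand{\IH}{\mathit{I\!H}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Sat}{\mathit{Sat}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
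\DeclareMathOperator{\Corr}{Corr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The cohomology of compactifications of $A_g$ in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Xbar_{g,s}$ be a nonsingular toroidal compactification of the $s$-th fiber power of the universal abelian variety over $A_g$. Canning, Petersen and Ta\"ibi gave a list containing all constituents of the Galois representation $H^k(\Xbar_{g,s},\Q_\ell)$ for $k\leq 23$. We show that in every degree this representation is, without semisimplification, a direct sum of Tate twists of intersection cohomology groups of Satake compactifications. For every $(g,s,k)$ we determine exactly which summands can occur. We also prove that the representation is semisimple: for all $\ell$ if $k\leq 23$, and in general for $\ell$ in a set of density one depending only on $k$.
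\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivic predictions}
Two kinds of conjectures bear on the $\ell$-adic cohomology of a smooth proper Deligne--Mumford stack over $\Z$. According to Grothendieck and Serre, it should be a semisimple representation of $G_\Q=\Gal(\overline\Q/\Q)$. According to Langlands, its irreducible summands should come from cuspidal automorphic representations of level one. Chenevier and Lannes \cite[Theorem F]{CL} classified the latter up to motivic weight $22$.

Let $A_g$ be the moduli stack of principally polarized abelian varieties, and $\pi^s:X_{g,s}\to A_g$ the $s$-th fiber power of the universal family. Canning, Petersen and Ta\"ibi confirmed the second prediction in low degree for the nonsingular toroidal compactifications $\Xbar_{g,s}$.

\begin{thm}[{\cite[Theorem 1.7]{CPT}}]\label{thm:CPT}
For $k\leq23$, each irreducible constituent of $H^k(\Xbar_{g,s},\Qlb)$ is a Tate twist of a constituent of the Galois representation attached to one of\footnote{We include $\Delta_{23,13}$, which appears in the tables of \cite{CPT} but not in the statement of their Theorem 1.4.}
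\begin{equation}\label{eq:list}
\begin{gathered}
1,\ \Delta_{11},\ \Delta_{15},\ \Delta_{17},\ \Delta_{19},\ \Delta_{21},\ \Delta_{23}^{(1)},\ \Delta_{23}^{(2)},\ \Sym^2\Delta_{11},\\
\Delta_{19,7},\ \Delta_{21,5},\ \Delta_{21,9},\ \Delta_{21,13},\ \Delta_{23,7},\ \Delta_{23,9},\ \Delta_{23,13}.
\end{gathered}
\end{equation}
\end{thm}

They also explain how to enlarge the list in higher degree \cite[Remark 2.5]{CPT}. Two questions remain. What is the optimal list for a given triple $(g,s,k)$? Are there nonsplit extensions between the constituents? We answer the first question for all $(g,s,k)$ and all $\ell$. We answer the second for all $\ell$ in the range of Theorem \ref{thm:CPT}, and for a set of primes $\ell$ of density one in every degree.

\subsection{The Satake compactification}
For a dominant weight $\lambda=(\lambda_1\geq\dots\geq\lambda_g\geq 0)$ of $\Sp_{2g}$, let $\V_\lambda$ be the associated local system of weight $|\lambda|$ on $A_g$. Ta\"ibi \cite{Ta} determined the semisimplification of $\IH^j(A_g^\Sat,\V_\lambda)$ in all degrees, as a sum of tensor products of spin and half-spin Galois representations. The following theorem gives conditions under which his formula describes the representation itself.

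\begin{thm}\label{thm:IH}
For every $N$ there are sets of primes $\mathcal L_N$ and $\mathcal P_N$ of Dirichlet density one with the following properties. Let $V=\IH^j(A_g^\Sat,\V_\lambda)$, where $\min(j+|\lambda|,\,g+\lambda_1)\leq N$.
\begin{enumerate}
\item If $\ell\in\mathcal L_N$, then $V$ is semisimple.
\item For every $\ell$, and every $p\in\mathcal P_N$ different from $\ell$, the action of $\Frob_p$ on $V$ is semisimple.
\item If $j+|\lambda|\leq 23$, or $g\leq2$, or $g+\lambda_1\leq 9$, then $V$ is semisimple for every $\ell$.
\end{enumerate}
\end{thm}

\begin{rem}
The case $\lambda=0$, $j\leq23$ is contained in \cite[Theorem 1.3]{CPT}, where it is proved using the vanishing of a Selmer group. The idea of deducing semisimplicity from the Eichler--Shimura relation is due to Nekov\'a\v r \cite{Ne}; see also \cite{FN,Le}, and \cite{Wu} for the relation on intersection cohomology. That relation alone does not suffice here, since the Hecke polynomial of a parameter can have multiple roots at every prime. We use instead the whole algebra of $p$-isogenies of Faltings and Chai \cite[Chapter VII]{FC}. A related algebra plays a central role in the work of Xiao and Zhu; see \cite{Zh}.
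\end{rem}

\subsection{Toroidal compactifications}
Fix $g\geq1$ and $s\geq 0$. Put $\delta_h=h(h+1)/2$ and $D=\delta_g+gs=\dim X_{g,s}$. Put $\epsilon_g=0$, and $\epsilon_h=1$ for $h<g$. Consider triples $(h,\lambda,m)$ in which $0\leq h\leq g$, the weight $\lambda$ is dominant for $\Sp_{2h}$, and $m\in\Z$. For $h=0$ we take $\lambda=0$. We call such a triple \emph{admissible} if
\begin{equation}\label{eq:adm}
|\lambda|\text{ is even},\qquad h+\lambda_1\leq g+s,\qquad \epsilon_h\leq m\leq D-\delta_h-|\lambda|-\epsilon_h .
\end{equation}

\begin{thm}\label{thm:main}
Let $\Xbar_{g,s}$ be a nonsingular toroidal compactification of $X_{g,s}$, and let $\ell$ be any prime.
\begin{enumerate}
\item There are integers $n(h,\lambda,m)\geq0$, indexed by the admissible triples, and for every $k$ an isomorphism of Galois representations
\[
H^k(\Xbar_{g,s},\Q_\ell)\simeq\bigoplus_{(h,\lambda,m)}\IH^{k-|\lambda|-2m}(A_h^\Sat,\V_\lambda)(-m)^{\oplus n(h,\lambda,m)}.
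\]
\item The conditions \eqref{eq:adm} are optimal. The cone decomposition has a refinement such that, for all its nonsingular refinements, $n(h,\lambda,m)>0$ for every admissible triple.
\end{enumerate}
\end{thm}

Thus an irreducible representation is a constituent of $H^k$ of some nonsingular toroidal compactification of $X_{g,s}$ if and only if it is a constituent of $\IH^{k-|\lambda|-2m}(A_h^\Sat,\V_\lambda)(-m)$ for an admissible triple. The summands with $h=g$ were split off in \cite[Lemma 5.1]{CPT}. Over $\C$, for $s=0$ and $g\leq4$, decompositions of this kind were studied by Grushevsky and Hulek \cite{GH}.

Combining Theorems \ref{thm:IH} and \ref{thm:main} gives the following.

\begin{thm}\label{thm:ss}
Let $\Xbar_{g,s}$ be a nonsingular toroidal compactification, and suppose $\min(k,g+s)\leq N$.
\begin{enumerate}
\item If $\ell\in\mathcal L_N$, then $H^k(\Xbar_{g,s},\Q_\ell)$ is semisimple.
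\item For every $\ell$, and every $p\in\mathcal P_N$ different from $\ell$, the action of $\Frob_p$ on it is semisimple.
\item If $k\leq23$, or $g\leq2$, or $g+s\leq9$, then it is semisimple for every $\ell$.
\end{enumerate}
For $k\leq23$ and every $\ell$, the representation $H^k(\Xbar_{g,s},\Qlb)$ is a direct sum of Tate twists of the Galois representations attached to \eqref{eq:list}.
\end{thm}

By \cite[Theorem 1.9]{CPT}, a nonsingular toroidal compactification of $A_g$ has non-Tate cohomology exactly when $g\geq7$. Theorem \ref{thm:main} locates the first degree in which this can happen.

\begin{cor}\label{cor:first}
\leavevmode
\begin{enumerate}
\item The least $k$ for which some nonsingular toroidal compactification of $A_g$ has non-Tate $H^k$ is given by the following table.
\[
\begin{array}{|c|c|c|c|c|}\hline
g&7&8&9,\,10&\geq11\\\hline
k&22&24&19&13\\\hline
\end{array}
\]
\item Let $g\geq2$. All nonsingular toroidal compactifications of $X_{g,s}$ have vanishing odd cohomology if and only if $g+s\leq8$.
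\end{enumerate}
\end{cor}

\begin{rem}
We do not prove semisimplicity for every $\ell$ in every degree. By Proposition \ref{prop:criterion}, it would follow from the irreducibility of the Galois representations attached to self-dual regular algebraic cuspidal representations of level one. We establish this irreducibility only for a set of primes of density one.
\end{rem}

\subsection{Plan of the paper}
Section \ref{sec:Satake} proves Theorem \ref{thm:IH}, using an irreducibility theorem whose proof occupies Section \ref{sec:irr}. Section \ref{sec:decomp} proves the first part of Theorem \ref{thm:main} and deduces Theorem \ref{thm:ss}. Section \ref{sec:occur} proves the second part and Corollary \ref{cor:first}.

\subsection*{Disclaimer}
Theorem \ref{thm:main} uses no automorphic input. Theorems \ref{thm:IH} and \ref{thm:ss} and Corollary \ref{cor:first} depend through \cite{Ta,CPT} on Arthur's classification \cite{Ar}. A proof of the weighted fundamental lemma, which was the outstanding ingredient when \cite{CPT} was written, has since appeared in the preprint \cite{HD}.

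\section{Intersection cohomology of the Satake compactification via isogenies}\label{sec:Satake}

\subsection{Parameters and Galois representations}
Our assertions are unaffected by extension of coefficients. We therefore work over $\Qlb$, which we identify with $\C$. We write $\chi$ for the cyclotomic character and $\Frob_p$ for the geometric Frobenius. The \emph{monodromy group} of a Galois representation is the Zariski closure of its image. A representation of $G_\Q$ has \emph{conductor one} if it is unramified outside $\ell$ and crystalline at $\ell$.

\begin{lem}\label{lem:conn}
The monodromy group of a representation of conductor one is connected, and each of its characters is a power of $\chi$.
\end{lem}
\begin{proof}
Every representation of the monodromy group again has conductor one. If it has finite image, it is unramified everywhere, hence trivial. If it is a character, it becomes unramified everywhere after a Tate twist.
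\end{proof}

Let $\Pi$ be the set of self-dual cuspidal representations $\pi$ of $\GL_{n,\Q}$ of level one, for varying $n$, whose infinitesimal character $w_1(\pi)>\dots>w_n(\pi)$ is regular and lies in $\Z^n$ or in $(\frac12+\Z)^n$. Put $w=w(\pi)=2w_1(\pi)$. By Harish-Chandra's finiteness theorem, there are finitely many $\pi\in\Pi$ with given $w(\pi)$.

To $\pi\in\Pi$ is attached a semisimple Galois representation $\rho_\pi$ with the following properties; see \cite[Theorem 2.1.1]{BLGGT} and \cite{BC}. It has conductor one, is pure of weight $w$, and has the distinct Hodge--Tate weights $w/2-w_a(\pi)$. For $p\ne\ell$, the eigenvalues of $\Frob_p$ are $p^{w/2}$ times those of the Satake parameter of $\pi_p$. Finally, $\rho_\pi$ carries a nondegenerate $(-1)^w$-symmetric pairing with values in $\Qlb(-w)$.

Fix $g$ and $\lambda$. A \emph{parameter} is a formal sum $\psi=\bigoplus_{i=0}^t\psi_i$, with $\psi_i=\pi_i[d_i]$ and $\pi_i\in\Pi$ a representation of $\GL_{n_i}$, such that the numbers
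\[
w_a(\pi_i)+\tfrac{d_i-1}2-b\qquad(0\leq i\leq t,\ 1\leq a\leq n_i,\ 0\leq b<d_i)
\]
are $0,\pm(\lambda_g+1),\dots,\pm(\lambda_1+g)$, each taken once. We number the terms so that $n_0d_0$ is odd. Put
\[
\rho_{\psi_i}=\bigoplus_{b=0}^{d_i-1}\rho_{\pi_i}\Bigl(\tfrac{w(\pi_i)+d_i-1}2-b\Bigr),\qquad\rho_\psi=\bigoplus_i\rho_{\psi_i}.
\]
The eigenvalues of $\Frob_p$ on $\rho_\psi$ are those of the Satake parameter $c_p(\psi)\in\SO_{2g+1}(\C)$.

By \cite[Theorem 4.7.2]{Ta}, recalled in \cite[\S2]{CPT}, the Hecke operators give a decomposition
\[
\IH^j(A_g^\Sat,\V_\lambda)=\bigoplus_\psi\IH^j_\psi
\]
of Galois representations. We use the following facts about it.
\begin{itemize}
\item[(T1)] Each $\IH^j_\psi$ is pure of weight $j+|\lambda|$ and has conductor one.
\item[(T2)] The spherical Hecke algebra of $\GSp_{2g}(\Q_p)$ acts semisimply on $\IH_\psi^\bullet$, through characters whose Satake parameters lie over $c_p(\psi)$. Here semisimplicity comes from the comparison with $L^2$-cohomology; see \cite[\S7]{CPT}.
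\item[(T3)] For $p\neq\ell$, the characteristic polynomial of $\Frob_p$ on $\IH^\bullet_\psi$ is that of
\[
p^{(\delta_g+|\lambda|)/2}\,S_0(c_0)\otimes\dots\otimes S_t(c_t).
\]
Here $c_i\in\Spin_{n_id_i}(\C)$ has the same eigenvalues in the standard representation as $\rho_{\psi_i}(\Frob_p)$. The representation $S_0$ is the spin representation, and $S_i$ is a half-spin representation for $i>0$.
\end{itemize}

We call $p$ \emph{regular} for $\psi$ if the $2g+1$ eigenvalues of $c_p(\psi)$ are distinct. This condition does not involve $\ell$.

\begin{lem}\label{lem:regular}
The regular primes for $\psi$ have density one.
\end{lem}
\begin{proof}
The monodromy group of $\rho_\psi$ is connected. It contains the Hodge--Tate cocharacter, which has distinct weights. The elements with a repeated eigenvalue therefore form a nowhere dense Zariski closed subset, and Chebotarev's theorem applies.
\end{proof}

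\subsection{Correspondences in characteristic \texorpdfstring{$p$}{p}}

\begin{prop}\label{prop:frob}
If $p\neq\ell$ is regular for $\psi$, then $\Frob_p$ acts semisimply on $\IH^\bullet_\psi$.
\end{prop}

Let $A$ be the Siegel moduli scheme over $\Z_p$ with a full level structure of level at least $3$ and prime to $p$. Let $j:A\to Y$ be its minimal compactification. On each geometric fiber of $Y$, write $K$ for $j_{!*}(\V_\lambda[\delta_g])$. Up to a shift, $\IH^\bullet_\psi$ is a Hecke and Galois stable subspace of $H^\bullet(Y_{\overline\Q_p},K)$.

Nearby cycles carry $K$ to $K$. Indeed, they commute with $j_!$ and $Rj_*$ on $\V_\lambda$, as one sees on a smooth toroidal compactification, and they are exact for the perverse $t$-structure. Hence $H^\bullet(Y_{\overline\Q_p},K)=H^\bullet(Y_{\overline{\mathbf F}_p},K)$; compare \cite[Proposition 4.5.2]{Ta}.

An isogeny of principally polarized abelian varieties has \emph{exponent} $m$ if it pulls back the polarization to $p^m$ times the polarization. Let $\mathrm{Isog}\to A\times A$ be the moduli scheme of such isogenies, for all $m\geq0$, which respect the level structure. Let $M=\GL_g\times\GL_1$ be the Siegel Levi subgroup of $G=\GSp_{2g}$. Let $\cH_G$ and $\cH_M$ be their spherical Hecke algebras at $p$. They are obtained from the subalgebras $\cH_G^+$ and $\cH_M^+$ supported on integral matrices by inverting the scalar matrix $p$. We need two results of Faltings and Chai \cite[VII.3--4]{FC}; see also \cite[\S4.2]{Moo}.
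\begin{itemize}
\item[(I1)] In every genus, the locus of a given exponent is proper over $A$. The ordinary locus is dense in its special fiber, and is finite and flat over the ordinary locus $A^\ord$ through either projection.
\item[(I2)] The top-dimensional cycles on the generic fiber of $\mathrm{Isog}$ form an algebra $\mathcal Z_\eta$ under composition. Those on the ordinary locus of the special fiber form an algebra $\mathcal Z^\ord$. There is a commutative square of algebras
\[
\begin{array}{ccc}
\cH_G^+&\longrightarrow&\mathcal Z_\eta\\
\downarrow&&\downarrow\\
\cH_M^+&\longrightarrow&\mathcal Z^\ord .
\end{array}
\]
The top arrow gives the Hecke correspondences, and the right arrow is specialization. The left arrow is the Satake transform, twisted by an unramified character of $M$. The graph of the Frobenius isogeny lies in the image of the bottom arrow.
\end{itemize}

We must let $\mathcal Z^\ord$ act on intersection cohomology. Work over $\overline{\mathbf F}_p$, and let $Y_h\subset Y$ be the smooth stratum lying over $A_h$. Call a closed subset $Z\subset Y\times Y$ \emph{allowable} if, for all $(y_1,y_2)\in Z$, the abelian varieties underlying $y_1$ and $y_2$ are related by an isogeny whose exponent is bounded in terms of $Z$. Unions and composites of allowable subsets are allowable. Writing $q_1,q_2:Z\to Y$ for the projections, put
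\[
\Corr_Z=\Hom(q_2^*K,q_1^!K)=H^0_Z(Y\times Y,K\boxtimes\mathbb DK).
\]
Define $\Corr_Z^\ord$ in the same way, with $A^\ord$ in place of $Y$.

\begin{lem}\label{lem:extend}
If $Z$ is allowable, the restriction map $\Corr_Z\to\Corr_Z^\ord$ is bijective.
\end{lem}
\begin{proof}
The complement of the ordinary locus in $Z$ is the union of the sets $Z_h=Z\cap(Y_h\times Y_h)$ for $h<g$, and of the non-ordinary part $Z_g$ of $Z\cap(A\times A)$. It suffices to show that the cohomology of $K\boxtimes\mathbb DK$ with supports in each $Z_h$ vanishes in degrees less than $2$. Recall that a lisse sheaf on a smooth variety has no cohomology in degrees less than $2c$ with supports in a subset of codimension at least $c$.

Let $h<g$. The $!$-restrictions of $K$ and $\mathbb DK$ to $Y_h$ have lisse cohomology sheaves \cite[\S\S2, 4]{Mor}. These lie in degrees at least $1-\delta_h$, by the defining property of the intermediate extension. Hence the $!$-restriction of $K\boxtimes\mathbb DK$ to $Y_h\times Y_h$ lies in degrees at least $2-2\delta_h$. By (I1) in genus $h$, the set $Z_h$ has codimension at least $\delta_h$ in $Y_h\times Y_h$. This gives the vanishing.

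On $A\times A$ the complex is a lisse sheaf in degree $-2\delta_g$. By (I1), the set $Z_g$ has codimension at least $\delta_g+1$, which again gives the vanishing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:frob}]
The algebra $\varinjlim_Z\Corr_Z$ acts on $H=H^\bullet(Y_{\overline{\mathbf F}_p},K)$. The two preimages of $A^\ord$ in an allowable set coincide, so restriction to $A^\ord$ respects composition. By Lemma \ref{lem:extend}, the algebra $\varinjlim_Z\Corr_Z^\ord$ therefore acts on $H$.

The universal isogeny identifies the two pullbacks of $\V_\lambda$ to $\mathrm{Isog}$, compatibly with composition. Combining this identification with the cycle class map gives a homomorphism $\mathcal Z^\ord\to\varinjlim_Z\Corr_Z^\ord$. Thus $\cH_M^+$ acts on $H$. The scalar matrix $p$ acts invertibly, so the action extends to $\cH_M$. The Frobenius correspondence of $K$ has allowable support and restricts to the class of the Frobenius isogeny. By Lemma \ref{lem:extend} and (I2), $\Frob_p$ acts as an element of $\cH_M$.

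Next we check that the induced action of $\cH_G$ is the usual one. Consider the closure in $Y\times_{\Z_p}Y$ of the support of an element of $\cH_G^+$. A point of its special fiber is the limit of an isogeny of bounded exponent over the fraction field of a discrete valuation ring. We may assume that both abelian varieties are semistable. The isogeny extends to the semiabelian models, and induces an isogeny of the same exponent between the abelian parts of their special fibers. So the special fiber of the closure is allowable.

Specialization of cohomological correspondences is compatible with the action on cohomology and with restriction to open subsets \cite[\S1.3]{Va}. Over $A^\ord$ it is given by specialization of cycles. Lemma \ref{lem:extend} and (I2) now identify the two actions of $\cH_G$.

Let $\theta$ be a character of $\cH_G$ occurring in $\IH_\psi^\bullet$. Since $\cH_M$ is commutative, it acts on the $\theta$-eigenspace of $H$, through the algebra $\cH_M\otimes_{\cH_G,\theta}\Qlb$. By the Satake isomorphism, this is the coordinate ring of the fiber over $\theta$ of
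\[
\widehat T/W_M\longrightarrow\widehat T/W_G ,
\]
where $\widehat T$ is the dual torus and $W_M\subset W_G$ are the Weyl groups. As $p$ is regular, $W_G$ acts freely on the points of $\widehat T$ above $\theta$. The fiber is therefore reduced, and its coordinate ring is a product of fields. Hence $\Frob_p$ is semisimple on the $\theta$-eigenspace, and we conclude by (T2).
\end{proof}

\subsection{From Frobenius elements to the Galois group}

\begin{prop}\label{prop:criterion}
If every $\rho_{\pi_i}$ is irreducible, then $V=\IH^j_\psi$ is semisimple.
\end{prop}
\begin{proof}
Let $\Gamma$ be the monodromy group of $V\oplus\rho_\psi\oplus\chi$. It is connected by Lemma \ref{lem:conn}. Let $U$ be its unipotent radical, which acts faithfully on $V$. Choose a Levi subgroup $H$ and a maximal torus $T\subset H$, and let $Q$ be the root lattice of $H$.

We claim that all weights of $T$ on $\End V$ lie in $Q$. The endomorphisms of a spin or half-spin representation form a summand of the even Clifford algebra. By (T3), every eigenvalue of $\Frob_p$ on $\End V$ is therefore an eigenvalue on
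\[
B=\bigotimes_i\textstyle\bigwedge^{\mathrm{even}}\rho_{\psi_i}.
\]
This is a closed condition, so it holds for every element of $\Gamma$. Thus every weight of $\End V$ is a weight of $B$.

Modulo $\Z\chi$, a weight of $B$ is a sum of terms $\nu+\nu'$, where $\nu$ and $\nu'$ are weights of the same $\rho_{\pi_i}$. By self-duality, $-\nu'-w(\pi_i)\chi$ is also a weight of $\rho_{\pi_i}$. By irreducibility, it is congruent to $\nu$ modulo $Q$. So the weights of $\End V$ lie in $Q+\Z\chi$. If an irreducible constituent $r$ of $\End V$ has its weights in $Q+m\chi$, then $\det r=\chi^{m\dim r}$. Since $r$ is pure of weight zero, $m=0$. This proves the claim.

Suppose $U\neq1$. Then $\operatorname{Lie}U\subset\End V$ is a nonzero representation of $H$ with weights in $Q$, so $0$ is one of its weights. Hence $\dim Z_\Gamma(T)>\dim T$. The conjugation map $\Gamma/Z_\Gamma(T)\times T\to\Gamma$ is then not dominant, so the semisimple elements are not dense in $\Gamma$. But the Frobenius elements at regular primes are semisimple by Proposition \ref{prop:frob}, and dense by Lemma \ref{lem:regular}. Therefore $U=1$.
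\end{proof}

\begin{lem}\label{lem:small}
Let $\pi\in\Pi$ be a representation of $\GL_n$. If $n\leq3$, or if $n=4$ and $w=w(\pi)$ is even, then $\rho_\pi$ is irreducible for every $\ell$.
\end{lem}
\begin{proof}
The constituents of $\rho_\pi$ are pairwise nonisomorphic, since the Hodge--Tate weights are distinct. By Lemma \ref{lem:conn} and purity, a constituent $r$ has determinant $\chi^{-w\dim r/2}$. So there is at most one constituent of dimension one. There is none if $n$ is even, because $w/2$ is then not a Hodge--Tate weight.

A constituent of dimension two satisfies $r^\vee\simeq r(w)$, so the pairing on $\rho_\pi$ is nondegenerate on it. If $w$ is even this is impossible, because connected subgroups of $\mathrm{GO}_2$ are abelian. As $w$ is even when $n=3$, this covers all cases.
\end{proof}

\begin{lem}\label{lem:five}
If $g=2$ and $\psi=\pi[1]$, then $\IH^\bullet_\psi$ is semisimple for every $\ell$.
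\end{lem}
\begin{proof}
By (T1) and (T3), $V=\IH^\bullet_\psi$ has dimension $4$ and is pure of weight $v=3+|\lambda|$. This is odd, since $-1$ acts on $\V_\lambda$ by $(-1)^{|\lambda|}$. So $V$ has no constituent of dimension one.

If $V$ is reducible, there is an exact sequence $0\to V_1\to V\to V_2\to0$ with $V_i$ irreducible of dimension two. As in Lemma \ref{lem:small}, $V_i^\vee\simeq V_i(v)$. At a regular prime the four eigenvalues in (T3) are distinct, so $V_1\not\simeq V_2$. Poincar\'e duality respects the decomposition by parameters, and gives $V^\vee\simeq V(v)$. Dualizing $V\to V_2$ thus embeds $V_2$ in $V$, and $V=V_1\oplus V_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IH}]
Consider the parameters that contribute in the range $\min(j+|\lambda|,g+\lambda_1)\leq N$. They satisfy $w_1(\pi_i)\leq N$ for all $i$. This is clear if $g+\lambda_1\leq N$, and follows from \cite[Lemmas 2.1 and 2.2]{CPT} if $j+|\lambda|\leq N$. Only finitely many $\pi_i$ therefore occur. Part (1) follows from Proposition \ref{prop:criterion} and Theorem \ref{thm:irr} below.

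If some $\pi_i$ is nontrivial, the bound on $w_1(\pi_i)$ also bounds all the integers $d_0,\dots,d_t$, by regularity. So there are finitely many parameters apart from those of the form $[2g+1]$, and for the latter every prime is regular. Part (2) follows from Lemma \ref{lem:regular} and Proposition \ref{prop:frob}.

For (3), it suffices to check that $\psi$ is as in Lemma \ref{lem:five}, or that every $\pi_i$ is as in Lemma \ref{lem:small}. For $j+|\lambda|\leq23$ this is read off from \cite[Proposition 2.3]{CPT}. For $g\leq2$ it follows from $\sum n_id_i\leq5$, since $w(\pi_i)$ is even when $d_i=1$. For $g+\lambda_1\leq9$ we have $w(\pi_i)\leq18$, so $n_i\leq2$ by \cite[Theorem F]{CL}.
\end{proof}

\section{Irreducibility in level one}\label{sec:irr}

\begin{thm}\label{thm:irr}
For $\pi\in\Pi$, the representation $\rho_\pi$ is irreducible for a set of primes $\ell$ of density one.
\end{thm}

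In arbitrary level, irreducibility is known for a set of primes of positive density \cite{PT}. It is known for a set of density one under hypotheses on the weights \cite{BLGGT}, on the dimension \cite{FW}, or on the type of the monodromy group \cite{Da}. These hypotheses do not cover all of $\Pi$. We use the splitting fields of Frobenius polynomials in the manner of Larsen and Pink \cite{LP}. The idea of combining complex conjugation on the coefficients with regularity comes from \cite{PT}.

Fix $\pi\in\Pi$, a representation of $\GL_n$ with $n\geq2$, and put $w=w(\pi)$.

\subsection{Self-dual constituents}
The next lemma is proved by the argument of \cite[Theorem 5.5.2]{BLGGT}.

\begin{lem}\label{lem:potaut}
For $\ell$ in a set of density one, the following holds. If every irreducible constituent $r$ of $\rho_\pi$ satisfies $r^\vee\simeq r(w)$, then $\rho_\pi$ is irreducible.
\end{lem}
\begin{proof}
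Let $r_1,\dots,r_t$ be the constituents, and fix an imaginary quadratic field $F$. By Lemma \ref{lem:conn}, the $r_a$ remain irreducible on all open subgroups. The pairing on $\rho_\pi$ is nondegenerate on each $r_a$, so $r_a|_{G_F}$ is polarized and totally odd. For large $\ell$ it is in the Fontaine--Laffaille range, hence potentially diagonalizable. For $\ell$ in a set of density one, its reduction is irreducible on $G_{F(\zeta_\ell)}$ by \cite[Proposition 5.3.2]{BLGGT}.

By \cite[Theorem 4.5.1]{BLGGT}, all the $r_a$ become cuspidal automorphic over one CM Galois extension $F'/F$. By solvable descent, the same holds over every intermediate field over which $F'$ is solvable. Brauer's theorem gives $1=\sum_jm_j\operatorname{Ind}_{F_j}^F\xi_j$ for such fields $F_j$ and characters $\xi_j$ of $\Gal(F'/F_j)$. Up to finitely many Euler factors,
\[
L(z,\pi_F\times\pi_F^\vee)=\prod_j\prod_{a,b}L\bigl(z,(r_a\otimes r_b^\vee)|_{G_{F_j}}\otimes\xi_j\bigr)^{m_j}.
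\]
By Jacquet--Shalika and Shahidi, an $L$-function on the right has a simple pole at $z=1$ if $a=b$ and $\xi_j=1$. Otherwise it is holomorphic and nonzero there. The product thus has a pole of order $t\sum_{\xi_j=1}m_j=t$. The base change $\pi_F$ is cuspidal, because $\pi$ has level one. So $t=1$.
\end{proof}

\subsection{Splitting fields of Frobenius polynomials}
Let $P_p$ be the characteristic polynomial of $\rho_\pi(\Frob_p)$, for any $\ell\neq p$. By \cite{Cl}, the coefficients of all the $P_p$ lie in a finite Galois extension $E$ of $\Q$. Moreover, for $\sigma\in J=\Gal(E/\Q)$, the polynomials $\sigma P_p$ belong to a representation $\pi^\sigma\in\Pi$ with the same infinitesimal character. Since these representations are unitary and self-dual, we may take $E$ totally real. Write $\rho_\sigma=\rho_{\pi^\sigma}$.

Let $\mathcal G_\ell$ be the monodromy group of $\chi\oplus\bigoplus_\sigma\rho_\sigma$. The sum of $n!$ copies of this representation is defined over $\Q_\ell$, so $\mathcal G_\ell$ is a connected reductive group over $\Q_\ell$. The image of $G_\Q$ is open in $\mathcal G_\ell(\Q_\ell)$ by \cite{Bo}. Call $\ell$ \emph{good} if $\mathcal G_\ell$ is unramified. The good primes have density one \cite[Proposition 8.9]{LP}.

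An ordering of the weights of each $\rho_\sigma$ embeds a geometric maximal torus of $\mathcal G_\ell$ in $\G_m\times(\G_m^n)^J$. Its image modulo $\mathfrak S_n^J$ is the Zariski closure of the points $(p^{-1},(\sigma P_p)_\sigma)$. Hence, as Serre observed, the orderings can be chosen so that the image is a subtorus $T_0$ independent of $\ell$. Put
\[
\Lambda_\sigma=\{\nu+\tfrac w2\chi:\nu\text{ a weight of }\rho_\sigma\}\subset X^*(T_0)_\Q ,
\]
and let $\fX$ be the span of these sets. We have $\Lambda_\sigma=-\Lambda_\sigma$. By Lemma \ref{lem:conn} and purity, $\fX$ is the span of the roots of $\mathcal G_\ell$ for every $\ell$, and $X^*(T_0)_\Q=\fX\oplus\Q\chi$.

Let $\Omega$ be the finite group of pairs $(x,\gamma)\in\GL(\fX)\times J$ such that $x\Lambda_\sigma=\Lambda_{\gamma\sigma}$ for all $\sigma$. It is the stabilizer of $T_0$ in $\mathfrak S_n^J\rtimes J$. Let $\Omega^0\subset\GL(\fX)$ be the kernel of $\Omega\to J$.

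Choose $t_p\in T_0(\overline\Q)$ above $(p^{-1},(\sigma P_p)_\sigma)$. Call $p$ \emph{generic} if all the $\sigma P_p$ are separable, and if $t_p$ lies in no translate of $T_0$ under $\mathfrak S_n^J\rtimes J$ other than $T_0$. These conditions define a dense open subset of $T_0$. For generic $p$, the Galois action on the coordinates of $t_p$ defines a homomorphism
\[
\varphi_p:G_\Q\longrightarrow\Omega
\]
over $J$, well defined up to $\Omega^0$-conjugacy. Every complex conjugation fixes $E$ and sends a root $\alpha$ to $p^w/\alpha$. Its image under $\varphi_p$ is therefore $-1$.

Call $\mu\in\fX^\vee$ \emph{separating} if it is injective on each $\Lambda_\sigma$. The stabilizer of such a form in $\Omega^0$ is trivial. By a \emph{datum} we mean a pair $(W,F)$ with the following properties. The group $W\subset\Omega^0$ is generated by reflections, and $\fX^W=0$. The element $F\in\Omega$ normalizes $W$ and fixes a separating form.

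Each prime $\ell$ gives a datum $(W_\ell,F_\ell)$, up to $\Omega^0$-conjugacy. Take $W_\ell$ to be the Weyl group of $\mathcal G_\ell$. The Hodge--Tate cocharacter gives a separating form $\mu_\ell$, well defined up to $W_\ell$. Our identification $\C\simeq\Qlb$ determines a decomposition group in $G_\Q$, in which we fix a Frobenius lift $\phi_\ell$. On the characters of a maximal $\Q_\ell$-torus of $\mathcal G_\ell$, the element $\phi_\ell$ acts through an element of $\Omega$ normalizing $W_\ell$, whose coset modulo $W_\ell$ is independent of the torus. This element preserves $W_\ell\mu_\ell$, because the conjugacy class of the Hodge--Tate cocharacter of a representation of $G_{\Q_\ell}$ is defined over $\Q_\ell$. Let $F_\ell$ be the unique element of the coset that fixes $\mu_\ell$. If $\ell$ splits completely in $E$, then $F_\ell\in\Omega^0$, and so $F_\ell=1$.

\begin{lem}\label{lem:tori}
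\leavevmode
\begin{enumerate}
\item If $p\neq\ell$ is generic, then $\varphi_p(\phi_\ell)$ is $\Omega^0$-conjugate to an element of $W_\ell F_\ell$.
\item Let $\ell_1\neq\ell_2$ be good primes, and let $x_i\in W_{\ell_i}F_{\ell_i}$. There is a generic $p$ such that $\varphi_p(\phi_{\ell_i})$ is $\Omega^0$-conjugate to $x_i$ for $i=1,2$.
\end{enumerate}
\end{lem}
\begin{proof}
For generic $p$, the connected centralizer of $\Frob_p$ in $\mathcal G_\ell$ is a maximal $\Q_\ell$-torus, and $\varphi_p(\phi_\ell)$ describes the action of $\phi_\ell$ on its characters. This proves (1).

For (2), apply Lang's theorem to the special fiber of a reductive model of $\mathcal G_{\ell_i}$, and lift the resulting torus. We obtain a maximal $\Q_{\ell_i}$-torus on whose characters $\phi_{\ell_i}$ acts by $x_i$. The rational conjugates of its generic elements form an open subset of $\mathcal G_{\ell_i}(\Q_{\ell_i})$ which meets every open subgroup. The image of $G_\Q$ in $\mathcal G_{\ell_1}(\Q_{\ell_1})\times\mathcal G_{\ell_2}(\Q_{\ell_2})$ is open, since its projections are open and are virtually pro-$\ell_1$ and pro-$\ell_2$. Now apply Chebotarev's theorem.
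\end{proof}

\begin{lem}\label{lem:split}
Let $L\supset E$ be a finite Galois extension of $\Q$. There is a set of primes $\ell$ of positive density which split completely in $L$ and satisfy $-1\in W_\ell$.
\end{lem}
\begin{proof}
Choose a good prime $\ell_1$, unramified in $L$, such that $\phi_{\ell_1}$ agrees on $L$ with a complex conjugation $c$. Then $\ell_1$ splits completely in $E$, so $F_{\ell_1}=1$. By Lemma \ref{lem:tori}(2) there is a generic $p$ with $\varphi_p(\phi_{\ell_1})=1$. The element $c\phi_{\ell_1}$ lies in $G_L$ and is sent to $-1$ by $\varphi_p$. By Chebotarev's theorem, a positive density of primes $\ell$ split completely in $L$ and satisfy $\varphi_p(\phi_\ell)=-1$. We conclude by Lemma \ref{lem:tori}(1).
\end{proof}

If $-1\in W_\ell$, then every irreducible representation of $\mathcal G_\ell$ is self-dual up to a power of $\chi$. By purity, the hypothesis of Lemma \ref{lem:potaut} then holds for all the $\rho_\sigma$. In particular, Lemmas \ref{lem:potaut} and \ref{lem:split} provide one prime $\ell_0$ for which $-1\in W_{\ell_0}$ and all the $\rho_\sigma$ are irreducible. It remains to show that $-1\in W_\ell$ for a set of primes of density one.

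\subsection{Reflection groups}

\begin{lem}\label{lem:refl}
Let $W'\subset\Omega^0$ be a reflection group containing $-1$, and let $\gamma\in J$. There is an element $y_0\in W'$ with the following property. Let $y$ be an $\Omega^0$-conjugate of $y_0$, and let $F'\in\Omega$ be an element above $\gamma$ which fixes a separating form. Then every datum $(W,F)$ with $F'y\in WF$ satisfies $-1\in W$.
\end{lem}
\begin{proof}
Let $R$ be the group generated by all reflections in $\Omega^0$. Write $R=\prod_aR_a$ and $\fX=\bigoplus_a\fX_a$, with $R_a$ an irreducible Weyl group acting on $\fX_a$. The group $\Omega$ permutes the indices $a$. Every reflection subgroup $W\subset R$ is the product of the groups $W_a=W\cap R_a$. Let $J_a$ be the nonempty set of $\sigma$ for which the projection $\Lambda_{\sigma,a}$ of $\Lambda_\sigma$ to $\fX_a$ is nonzero.

\emph{Step 1. If $F\in\Omega$ fixes a separating form $\mu$ and $J_{Fa}=J_a$, then $Fa=a$.}
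At the prime $\ell_0$ each $\rho_\sigma$ is irreducible, so it is a tensor product over the simple factors of the monodromy group. Hence $\Lambda_\sigma=\prod_a\Lambda_{\sigma,a}$. Choose a root $\alpha\in\fX_a$ of $\mathcal G_{\ell_0}$. For $\sigma\in J_a$, the set $\Lambda_{\sigma,a}$ spans $\fX_a$, because its span is stable under $R_a$. It thus contains a weight not fixed by the reflection in $\alpha$, and so it contains two weights differing by $\alpha$. Applying $F$, we see that $\Lambda_{\sigma,Fa}$ contains two weights differing by $F\alpha$, for each $\sigma\in J_{Fa}=J_a$. If $Fa\neq a$, then $\alpha-F\alpha$ is a nonzero difference of two elements of $\Lambda_\sigma$. It is killed by $\mu$, a contradiction.

\emph{Step 2. The action on a single factor.}
Since $-1\in R$, each $R_a$ has type $A_1$, $B_m$, $D_m$ with $m\geq4$ even, $E_7$, $E_8$, $F_4$ or $G_2$. Suppose that $F\in\Omega$ fixes $a$ and a separating form. Then $F$ acts on $\fX_a$ by a rational isometry preserving a chamber. It cannot exchange long and short root lines, because $2$ and $3$ are not rational squares. So it acts by an automorphism of the Dynkin diagram. This action is trivial unless $R_a$ has type $D$. In type $D_m$ with $m\geq6$, it is a signed permutation with trivial image in $\mathfrak S_m$.

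A reflection subgroup of $W(D_m)$ without nonzero fixed vectors has the form $\prod W(D_{m_i})$, for a partition of the coordinates into blocks of sizes $m_i\geq2$. It contains $-1$ if and only if all $m_i$ are even. This holds if and only if its image in $\mathfrak S_m$ contains an involution without fixed points. For $m=4$ it always holds.

\emph{Step 3. The element $y_0$.}
Choose representatives for the orbits of $\langle\gamma\rangle$ on the subsets of $J$. Call $a$ \emph{marked} if $J_a$ is one of these representatives. Define the components of $y_0\in\prod W'_a$ as follows.
\begin{itemize}
\item If $a$ is unmarked, take $1$.
\item If $a$ is marked and $R_a$ has type $D_m$ with $m\geq6$, take an element whose image in $\mathfrak S_m$ is an involution without fixed points.
\item For all other marked $a$, take $-1$.
\end{itemize}
The group $\Omega^0$ preserves the set of marked indices, so $y$ has the same description as $y_0$.

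\emph{Step 4. Conclusion.}
Put $x=F'y\in WF$. The elements $x$, $F$ and $F'$ permute the indices in the same way. By Step 1 applied to the powers of $F'$, each orbit contains exactly one marked index $a$. Let $f$ be the length of this orbit. On $\fX_a$ we have
\[
F'^fy_a=x^f\in W_aF^f .
\]
If $R_a$ is not of type $D$, Step 2 gives $-1=y_a\in W_a$. If it has type $D_m$ with $m\geq6$, Step 2 shows that the image of $W_a$ in $\mathfrak S_m$ contains the image of $y_a$, so again $-1\in W_a$. In type $D_4$ this is automatic. Since $F$ normalizes $W$, the same holds for every index in the orbit. Hence $-1\in W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
Suppose that the primes with $-1\notin W_\ell$ have positive upper density. Let $C\subset\Omega$ be the union of the cosets $WF$ over all data with $-1\notin W$. It is stable under conjugation. Put
\[
\mathcal C=\bigcap_{p\text{ generic}}\varphi_p^{-1}(C)\subset G_\Q .
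\]
By Lemma \ref{lem:tori}(1) and Chebotarev's theorem, the Haar measure of each finite subintersection is at least that upper density. So $\mathcal C$ has positive measure.

Approximating $\mathcal C$ by these finite subintersections, we find a finite Galois extension $L\supset E$ of $\Q$ and a coset $\gamma_0G_L$ in which $\mathcal C$ has relative measure greater than $1-1/|\Omega|$. A nonempty fiber of $\varphi_p$ on this coset has relative measure at least $1/|\Omega|$, so it meets $\mathcal C$. Therefore
\[
\varphi_p(\gamma_0G_L)\subset C\qquad\text{for all generic }p.
\]

After conjugating $\gamma_0$, we may choose a good prime $\ell_1$ with $\phi_{\ell_1}\in\gamma_0G_L$. By Lemma \ref{lem:split}, choose a good prime $\ell_2\neq\ell_1$ which splits completely in $L$ and has $-1\in W_{\ell_2}$. Apply Lemma \ref{lem:refl} to $W_{\ell_2}$ and the image of $\gamma_0$ in $J$, obtaining $y_0$. By Lemma \ref{lem:tori}(2), there is a generic $p$ such that $\varphi_p(\phi_{\ell_1})$ and $\varphi_p(\phi_{\ell_2})$ are $\Omega^0$-conjugate to $F_{\ell_1}$ and $y_0$. Lemma \ref{lem:refl} says that their product is not in $C$. But $\phi_{\ell_1}\phi_{\ell_2}\in\gamma_0G_L$, a contradiction.

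Thus $-1\in W_\ell$ for a set of primes of density one, and Lemma \ref{lem:potaut} completes the proof.
\end{proof}

\section{Decomposing the cohomology of toroidal compactifications}\label{sec:decomp}

\subsection{Cohomology of the strata}
From now on we work with coarse spaces over $\Q$. The cone decomposition of a nonsingular compactification $\Xbar=\Xbar_{g,s}$ is simplicial, so $\Xbar$ is a rational homology manifold. Our arguments apply to every simplicial decomposition. Let $f:\Xbar\to A_g^\Sat$ be the natural map, and put $\cK=Rf_*\Qlb$.

We also write $\V_\lambda$ for the direct image of $\V_\lambda$ on the coarse space of $A_h$. It vanishes if $|\lambda|$ is odd. For $|\lambda|$ even, the perverse sheaves $\V_\lambda[\delta_h]$ are geometrically simple and pairwise nonisomorphic, because arithmetic subgroups are Zariski dense in $\Sp_{2h}$. Let $\IC_{h,\lambda}$ be the intermediate extension of $\V_\lambda[\delta_h]$ to $A_g^\Sat$. Its cohomology in degree $j-\delta_h$ is $\IH^j(A_h^\Sat,\V_\lambda)$.

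For $0\leq h\leq g$, put
\[
r=g-h,\qquad u=r+s,\qquad e=\tbinom{r+1}2+rs,\qquad\text{so that}\qquad D-\delta_h=hu+e.
\]
We recall the stratification of $f^{-1}(A_h)$ from \cite{FC} and \cite[\S3]{CPT}. The strata correspond to the orbits of cones $\tau$ of rank $r$. These cones can be taken in the $e$-dimensional space $\Sym^2(\mathbf R^r)\oplus(\mathbf R^r)^s$, on which $\GL_r(\Z)\ltimes(\Z^r)^s$ acts. The stratum of $\tau$ is the quotient, by the finite stabilizer $G(\tau)$, of a torsor over $X_{h,u}$ under a split torus of rank $e-\dim\tau$.

\begin{lem}\label{lem:strata}
\leavevmode
\begin{enumerate}
\item On the stack $A_h$, the sheaf $\V_\lambda(-m)$ occurs in $R^\bullet\pi^u_*\Qlb$ if and only if $\lambda_1\leq u$ and $0\leq m\leq hu-|\lambda|$. It then occurs in degree $|\lambda|+2m$, and there are no other constituents.
\item Every simple constituent of a perverse cohomology sheaf of $\cK|_{A_h}$ has the form $\V_\lambda(-m)[\delta_h]$, with $|\lambda|$ even, $\lambda_1\leq u$ and $m\leq D-\delta_h-|\lambda|-\epsilon_h$.
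\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Lemma 4.1]{CPT}, the constituents in (1) are sheaves $\V_\lambda(-m)$ in degree $|\lambda|+2m$, with $\lambda_1\leq u$ and $m\geq0$. If $\lambda_1\leq u$, then $\V_\lambda$ occurs in $\bigotimes_{i=1}^u\bigwedge^{\lambda'_i}\V_1$, where $\lambda'$ is the transposed partition. The hard Lefschetz theorem for the fibers, which have dimension $hu$, now gives exactly the stated range of $m$.

The compactly supported cohomology of a split torus of rank $b$ consists of twists $\Qlb(-a)$ with $0\leq a\leq b$. Here $b=e-\dim\tau\leq e-\epsilon_h$. Passing to a finite quotient selects a direct summand. Part (2) therefore follows from (1), the Leray spectral sequence and the stratification.
\end{proof}

\subsection{The decomposition over \texorpdfstring{$\Q$}{Q}}

\begin{prop}\label{prop:decomp}
There are unipotent representations $M_{h,\lambda,m}$ of $G_\Q$, indexed by the admissible triples, and an isomorphism over $\Q$
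\begin{equation}\label{eq:decomp}
\cK\simeq\bigoplus_{(h,\lambda,m)}\IC_{h,\lambda}(-m)\otimes M_{h,\lambda,m}\,[-\delta_h-|\lambda|-2m].
\end{equation}
Their dimensions $n(h,\lambda,m)$ satisfy
\begin{equation}\label{eq:sym}
n(h,\lambda,m)=n(h,\lambda,D-\delta_h-|\lambda|-m).
\end{equation}
\end{prop}
\begin{proof}
By Chow's lemma and resolution of singularities, choose a birational morphism to $\Xbar$ from a smooth projective variety $\widetilde X$. Let $\widetilde\cK$ be the direct image on $A_g^\Sat$ of its constant sheaf. Since $\Xbar$ is a rational homology manifold, pullback and trace make $\cK$ a direct summand of $\widetilde\cK$.

The relative hard Lefschetz theorem \cite{BBD} and Deligne's criterion \cite{De} give morphisms ${}^pH^i(\widetilde\cK)[-i]\to\widetilde\cK$ over $\Q$ which induce the identity on ${}^pH^i$. Composing with the inclusion and projection of the summand, we get
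\[
\cK\simeq\bigoplus_iP^i[-i],\qquad P^i={}^pH^i(\cK).
\]
By \cite{BBD}, each $P^i$ is geometrically semisimple, and is pure of weight $i$ at almost all primes.

Let $P$ be a geometrically semisimple perverse sheaf, and let $z$ be a closed immersion with open complement $j$. The composite
\[
z_*{}^pH^0(z^!P)\longrightarrow P\longrightarrow z_*{}^pH^0(z^*P)
\]
is an isomorphism, since this can be checked over $\overline\Q$. It follows that $P=j_{!*}j^*P\oplus z_*{}^pH^0(z^*P)$ over $\Q$. Applying this to the successive strata of $A_g^\Sat$, we write $P^i$ as the sum of the intermediate extensions of perverse sheaves $P^i_h$ on the $A_h$.

Each $P^i_h$ is a summand of ${}^pH^i(\cK|_{A_h})$, so Lemma \ref{lem:strata}(2) describes its constituents. As $P_h^i$ is geometrically semisimple, the evaluation map
\[
\bigoplus_\lambda\V_\lambda[\delta_h]\otimes\Hom_{\overline\Q}(\V_\lambda[\delta_h],P_h^i)\longrightarrow P^i_h
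\]
is an isomorphism, and it is defined over $\Q$. The constituents of the Galois representation $\Hom_{\overline\Q}(\V_\lambda[\delta_h],P^i_h)$ have the form $\Qlb(-m)$. Purity forces $i=\delta_h+|\lambda|+2m$, so only one value of $m$ occurs. This gives \eqref{eq:decomp}, with all the conditions of \eqref{eq:adm} except the lower bound on $m$.

Verdier duality exchanges $P^i$ and $P^{2D-i}$ up to a twist, and $\IC_{h,\lambda}$ is geometrically self-dual. This proves \eqref{eq:sym}, which turns the upper bound on $m$ into the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Taking cohomology in \eqref{eq:decomp}, we write $H^k(\Xbar,\Qlb)$ as a direct sum of representations $I\otimes M$, where
\[
I=\IH^{k-|\lambda|-2m}(A_h^\Sat,\V_\lambda)(-m),\qquad M=M_{h,\lambda,m}.
\]
It remains to show that $G_\Q$ acts trivially on $M$ whenever $I\otimes M\neq0$.

The representation $I\otimes M$ is a summand of $H^k(\widetilde X,\Qlb)$, so it is Hodge--Tate at $\ell$. Since $M$ is unipotent, $I$ embeds in $I\otimes M$ and is Hodge--Tate as well. Hence so is $M\subset I^\vee\otimes I\otimes M$. If the action on $M$ were nontrivial, some subquotient would be a nonsplit extension of the trivial representation by itself. By the Kronecker--Weber theorem, its class would be a nonzero multiple of $\log\chi$. Such an extension is not Hodge--Tate.
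\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ss}]
Each summand $\IH^j(A_h^\Sat,\V_\lambda)(-m)$ in Theorem \ref{thm:main}(1) satisfies
\[
h\leq g,\qquad j+|\lambda|\leq k,\qquad h+\lambda_1\leq g+s.
\]
So (1)--(3) follow from Theorem \ref{thm:IH}. For $j+|\lambda|\leq23$, the semisimplification of such a summand is a sum of Tate twists of the representations attached to \eqref{eq:list}, by \cite[Theorem 2.4]{CPT}. Together with (3), this gives the last assertion.
\end{proof}

\section{Non-vanishing of multiplicities and non-Tate cohomology}\label{sec:occur}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
If one simplicial decomposition refines another, the complex $\cK$ of the coarser one is a summand of that of the finer one. Thus the multiplicities can only increase under refinement. It therefore suffices to treat one value of $h$ at a time. There are three cases.

\emph{The case $h=g$.} Here $n(g,\lambda,m)$ is the multiplicity of $\V_\lambda(-m)$ in $R^\bullet\pi^s_*\Qlb$. It is positive by Lemma \ref{lem:strata}(1).

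\emph{The case $e=1$.} Then $s=0$ and $h=g-1$, and the admissible range is $\lambda_1\leq1$ and $1\leq m\leq h-|\lambda|$. The preimage of $A_h$ is $X_{h,1}/\{\pm1\}$. By Lemma \ref{lem:strata}(1), the sheaf $\V_\lambda(-m)$ occurs in $\cK|_{A_h}$ in degree $|\lambda|+2m$.

The only term of \eqref{eq:decomp} whose support is larger than $A_h^\Sat$ is $\IC_{g,0}[-\delta_g]$. Since $A_h$ has codimension $g$, the restriction of this term to $A_h$ vanishes in degrees at least $g$. Hence $n(h,\lambda,m)>0$ when $|\lambda|+2m\geq g$. The remaining values of $m$ follow from the symmetry $m\mapsto g-|\lambda|-m$ of \eqref{eq:sym}.

\emph{The case $e\geq2$.} First pass to the barycentric subdivision. The rays of any one cone are then pairwise inequivalent, since they are barycenters of cones of different dimensions. Consequently distinct faces of a cone are inequivalent, and the stabilizer of a cone fixes it pointwise.

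Choose a cone $\tau$ of rank $r$ and of the maximal dimension $e$. Its stabilizer acts trivially on $\Sym^2(\mathbf R^r)\oplus(\mathbf R^r)^s$. So $G(\tau)$ is trivial if $s>0$, and equals $\{\pm1\}$ if $s=0$. In either case it acts trivially on the even cohomology of the fibers of $X_{h,u}\to A_h$.

Now perform the star subdivision at the barycenter of $\tau$ and at all its translates. This is well defined, because no cone has two translates of $\tau$ as faces. Let $\cK'$ and $n'$ refer to the new decomposition. The cones of rank less than $r$ are unchanged, so $n'(h',\cdot,\cdot)=n(h',\cdot,\cdot)$ for $h'>h$. In rank $r$, the orbit of $\tau$ is replaced by $\binom ej$ orbits of cones of dimension $j+1$ for each $0\leq j<e$, all with stabilizer $G(\tau)$.

We compute in the Grothendieck group of constructible sheaves on the coarse space of $A_h$, and write $L=[\Qlb(-1)]$. A torus of rank $b$ contributes a factor $(L-1)^b$, so
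\begin{align*}
[\cK'|_{A_h}]-[\cK|_{A_h}]
&=\Bigl(\sum_{j=0}^{e-1}\binom ej(L-1)^{e-1-j}-1\Bigr)\,[R^{\mathrm{even}}\pi^u_*\Qlb]\\
&=(L+L^2+\dots+L^{e-1})\,[R^{\mathrm{even}}\pi^u_*\Qlb].
\end{align*}
On the other hand, in \eqref{eq:decomp} the terms with $h'>h$ cancel in this difference, and those with $h'<h$ restrict to zero. As $|\lambda|+2m$ is even, the difference equals
\[
\sum_{\lambda,m}\bigl(n'(h,\lambda,m)-n(h,\lambda,m)\bigr)\,[\V_\lambda(-m)].
\]
By Lemma \ref{lem:strata}(1), we get $n'(h,\lambda,m)>n(h,\lambda,m)$ whenever $|\lambda|$ is even, $\lambda_1\leq u$ and $1\leq m\leq hu-|\lambda|+e-1$. Since $hu+e=D-\delta_h$, these are exactly the admissible triples.
\end{proof}

\begin{rem}
In particular, the lower bound $m\geq\binom{r+1}2+rs$ stated in \cite[Proposition 4.4]{CPT} should be replaced by $m\geq\epsilon_{g-r}$. This weaker bound, which Proposition \ref{prop:decomp} supplies, is all that the application to holomorphic forms in \cite[\S6]{CPT} requires.
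\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:first}]
We use the following facts from \cite[Theorems 1.3 and 2.4]{CPT}.
\begin{itemize}
\item The least weight of a non-Tate constituent of any $\IH^\bullet(A_h^\Sat,\V_\lambda)$ is $11$. It is attained for $(h,\lambda)=(1,(10))$, where $h+\lambda_1=11$.
\item For $h+\lambda_1\leq10$, there are two sources of non-Tate constituents of weight at most $23$. One is $\rho_{\Delta_{17}}$, of weight $17$, for $(h,\lambda)=(2,(7,7))$. The other is $\Sym^2\rho_{\Delta_{11}}$, of weight $22$, for $4\leq h\leq7$ and $\lambda=((7-h)^4,0^{h-4})$.
\item For $\lambda=0$, the only non-Tate group of weight at most $23$ is $\IH^{22}(A_7^\Sat)$.
\end{itemize}
When $s=0$, the only admissible triple with $h=g$ is $(g,0,0)$. For $h<g$ we have $m\geq1$, so a constituent of weight $v$ contributes only in degrees at least $v+2$. If $h\leq g-2$ and $h+\lambda_1\leq g$, then $m=1$ is admissible, so this degree is attained by Theorem \ref{thm:main}(2). The least degree is therefore $22$ for $g=7$, it is $22+2$ for $g=8$, it is $17+2$ for $g=9,10$, and it is $11+2$ for $g\geq11$. This proves (1).

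For (2), suppose first that $g+s\geq9$. Then $(2,(7,7),\epsilon_2)$ is admissible, and gives odd cohomology for a sufficiently fine compactification.

Suppose now that $g+s\leq8$. By \cite[Theorem F]{CL}, the contributing parameters involve only $1$, $\Delta_{11}$ and $\Delta_{15}$. Each has the form $\psi'\oplus[2d+1]$, where $\psi'$ is empty or one of
\[
\Delta_{11}[2],\quad\Delta_{15}[2],\quad\Delta_{11}[2]\oplus\Delta_{15}[2],\quad\Delta_{11}[4],\quad\Delta_{11}[6].
\]
Their contributions in all degrees are computed in \cite[proof of Theorem 2.4, and Remark 2.5]{CPT}. They are sums of Tate twists of $1$ and $\Sym^2\rho_{\Delta_{11}}$, all of even weight. By Theorem \ref{thm:main}(1) and purity, the odd cohomology of $\Xbar_{g,s}$ vanishes.
\end{proof}

\end{document}
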